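\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Spectral gap for products of compact groups and applications}
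\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a compact Lie group or a finitely generated virtually pro-$p$ group, with finite abelianization, and let $H$ be any compact group. We prove that a random walk generating a dense subgroup of $G\times H$ has a spectral gap whenever its two marginals do. This settles the product problem of Lindenstrauss and Varj\'u for compact semisimple Lie groups, including $\SU(2)\times\SU(2)$. When $G$ is connected and semisimple and shares no quotient with $H$, the gap is comparable to the smaller marginal gap, with a constant independent of $H$. We obtain similar results for finite simple groups of bounded rank and for towers of group extensions.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mu$ be a Borel probability measure on a compact group $K$. Its \textbf{spectral gap} is
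\[
\gap(\mu)=\inf\Big\{\tfrac12\int\|kf-f\|^2\dd\mu(k) : f\in L^2_0(K),\ \|f\|=1\Big\},
\]
where $K$ acts by left translation on the space $L^2_0(K)$ of functions of mean zero. We say that $\mu$ \textbf{has a spectral gap} if this number is positive, and that $\mu$ is \textbf{adapted} if its support generates a dense subgroup.

A measure $\mu$ on a product $G\times H$ can have a spectral gap only if it is adapted and its marginals $\mu_G$ and $\mu_H$ have spectral gaps. The \textbf{product problem} asks whether these conditions suffice. Lindenstrauss and Varj\'u \cite{LV} raised it in quantitative form for $\SL_2(\F_p)\times\SL_2(\F_p)$, where one wants a bound independent of $p$. Golsefidy and Srinivas solved that case \cite{GS1} and went on to treat wider families of finite groups \cite{GS2}. For infinite groups, the strongest earlier result we know of gives the following.

\begin{theorem}[Golsefidy, Mallahi-Karai and Mohammadi \cite{GMM}]\label{thm:GMM}
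Let $G$ and $H$ be compact real or $p$-adic analytic groups with simple Lie algebras, and suppose that they are not locally isomorphic. A symmetric adapted measure on $G\times H$ has a spectral gap if both of its marginals do.
\end{theorem}

These works build on the method of Bourgain and Gamburd, and they use the structure of both factors. Theorem~\ref{thm:GMM} does not apply to $\SU(2)\times\SU(2)$ or to $\SL_2(\Z_p)\times\SL_2(\Z_p)$, nor to the product of $\SU(2)$ with a general profinite group. As far as we know, all three cases were open.

Our main result places no condition on the second factor. Throughout, compact groups are metrizable, and finite generation and abelianization are understood topologically.

\begin{theorem}\label{thm:main}
Let $G$ be a finite product of compact Lie groups and finitely generated virtually pro-$p$ groups, for any primes $p$, and suppose that $G$ has finite abelianization. Let $H$ be any compact group. For a probability measure $\mu$ on $G\times H$ the following are equivalent:
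\begin{enumerate}
\item[(i)] $\mu$ has a spectral gap;
\item[(ii)] $\mu$ is adapted, and $\mu_G$ and $\mu_H$ have spectral gaps.
\end{enumerate}
\end{theorem}

The theorem covers compact $p$-adic analytic groups with semisimple Lie algebra, and also groups such as $\SL_3(\F_p[[t]])$. Some hypothesis on $G$ is necessary, as Example~\ref{ex} shows.

The proof shows that any almost invariant vector gives rise to one in which $G$ acts through a representation from a short list. The property required of the list is the following.

\begin{definition}
A set $\mathcal T$ of non-trivial irreducible representations of $G$ is a \textbf{test set} if it contains every non-trivial one-dimensional representation, and if $\pi\otimes\bar\pi$ contains a member of $\mathcal T$ whenever $\pi$ is irreducible of dimension greater than one.
\end{definition}

For instance, the adjoint representation alone is a test set for $\SU(n)$. Every group $G$ in Theorem~\ref{thm:main} has a finite test set.

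The reduction to a test set works for any group extension of measure preserving systems, and it loses only an absolute constant. In the next two statements $\mu$ is a probability measure on a locally compact, second countable group $\Gamma$, which acts on the compact group $G$ through a continuous homomorphism $\Gamma\to G$. Group extensions, and the gaps of systems and representations, are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:lift}
Let $\mathcal T$ be a test set for $G$, and let the $\Gamma$ system $X$ be a group extension of $Y$. Then
\[
\gap(G\times X)\ \ge\ \frac1{200}\min\Big\{\gap(G\times Y),\ \gap(X),\ \inf_{\tau\in\mathcal T}\gap\big(\tau\otimes L^2(X)\big)\Big\}.
\]
\end{theorem}

The reverse inequality holds with constant $1$. Induction along group extensions, as in Furstenberg's work on disjointness \cite{Fur}, leads to the following extension of Theorem~\ref{thm:main}.

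\begin{corollary}\label{cor:tower}
Suppose that $\mu$ is adapted and that $G$ has a finite test set. Let $X$ be obtained from the one-point system by finitely many group extensions. If $G$ and $X$ have spectral gaps and $G\times X$ is ergodic, then $G\times X$ has a spectral gap.
\end{corollary}

Our next two theorems give bounds that do not depend on $H$. They show that, given the marginal gaps, the only obstruction comes from a common quotient of $G$ and $H$. An infimum over the empty set is taken to be $\infty$.

\begin{theorem}\label{thm:uniform}
Let $G$ be as in Theorem~\ref{thm:main}, with its Lie factors connected and semisimple. There are $c>0$ and a finite test set $\mathcal T$ with the following property. For every compact group $H$ and every probability measure $\mu$ on $G\times H$,
\[
\gap(\mu)\ \ge\ c\min\Big\{\gap(\mu_G),\ \gap(\mu_H),\ \inf_{\tau,\sigma}\gap(\bar\tau\otimes\sigma)\Big\},
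\]
where $\tau$ runs over $\mathcal T$ and $\sigma$ runs over the representations of $H$ on the space of $\tau$ with $\sigma(H)=\tau(G)$. In particular, if $G$ and $H$ have no non-trivial common quotient, then
\[
\gap(\mu)\ge c\min\{\gap(\mu_G),\gap(\mu_H)\}.
\]
\end{theorem}

\begin{theorem}\label{thm:finite}
For every $r$ there is $c>0$ with the following property. If $G$ is a finite simple group of Lie type of rank at most $r$, $H$ is a compact group and $\mu$ is a probability measure on $G\times H$, then
\[
\gap(\mu)\ \ge\ c\min\Big\{\gap(\mu_G),\ \gap(\mu_H),\ \inf_\phi\mu\{(g,h):g\ne\phi(h)\}\Big\},
\]
where $\phi$ runs over the continuous surjective homomorphisms $H\to G$.
\end{theorem}

We give three applications. It is a well-known problem whether every adapted measure on a compact connected simple Lie group has a spectral gap. We do not address that problem, but we reduce the semisimple case to it, one measure at a time.

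\begin{corollary}\label{cor:semisimple}
An adapted measure on a compact connected semisimple Lie group has a spectral gap if and only if its image in every simple quotient with trivial centre has one.
\end{corollary}

The second application concerns many factors. It is a counterpart for Lie groups of the results of Gowers and Viola \cite{GV} and of Derksen, Lee and Viola \cite{DLV} on convolutions of pairwise uniform measures on finite groups.

\begin{corollary}\label{cor:many}
Let $S$ be a compact connected simple Lie group with trivial centre. There is $C$ such that, for every $m\ge2$ and every probability measure $\mu$ on $S^m$,
\[
\gap(\mu)\ge m^{-C}\min_{i<j}\gap(\mu_{ij}),
\]
where $\mu_{ij}$ is the marginal on the coordinates $i$ and $j$.
\end{corollary}

The third combines a real spectral gap with expansion modulo all integers.

\begin{corollary}\label{cor:congruence}
Let $\Gamma\le\SL_d(\Z)$ be Zariski dense and generated by a finite symmetric set $F$. Let $\rho:\Gamma\to\SU(2)$ be a homomorphism whose image is dense and consists of matrices with algebraic entries. Write $\Gamma_q$ for the image of $\Gamma$ modulo $q$. Then the spectral gap of the uniform measure on $F$, pushed forward to $\SU(2)\times\Gamma_q$, is bounded below by a positive constant independent of $q\ge2$.
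\end{corollary}

\paragraph{Structure of the paper:}
Section~\ref{sec:prelim} sets up notation, and Section~\ref{sec:test} constructs finite test sets. Section~\ref{sec:lift} contains the main argument, which proves Theorem~\ref{thm:lift}, Corollary~\ref{cor:tower} and Theorem~\ref{thm:main}. Theorems~\ref{thm:uniform} and~\ref{thm:finite} are proved in Section~\ref{sec:uniform}, and the applications in Section~\ref{sec:app}. Section~\ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

Fix a locally compact, second countable group $\Gamma$ and a Borel probability measure $\mu$ on it. Representations are unitary and strongly continuous. We write $V_\rho$ for the space of $\rho$ and $\bar\rho$ for the conjugate representation. Linear maps between finite-dimensional Hilbert spaces always carry the Hilbert--Schmidt norm.

\subsection{Spectral gap}

The \textbf{energy} of $v\in V_\rho$ is
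\[
\En(v)=\Big(\int\|\rho(\gamma)v-v\|^2\dd\mu(\gamma)\Big)^{1/2}.
\]
This is a seminorm, and $\En(v)\le2\|v\|$. We put
\[
\gap(\rho)=\gap_\mu(\rho)=\inf\{\En(v)^2/2:\|v\|=1\}.
\]
The gap of a direct sum is the infimum of the gaps of the summands, and $\gap(\bar\rho)=\gap(\rho)$.

Let $\nu$ be the average of $\mu$ and its image under inversion, and set $\Delta=I-\int\rho\dd\nu$. Then $\En(v)^2=2\langle\Delta v,v\rangle$, so $\gap(\rho)$ is the bottom of the spectrum of $\Delta$. If $\mu$ is adapted, the kernel of $\Delta$ is the space of invariant vectors.

\subsection{Changing the speed of the walk}

For $t>0$ let $\mu_t=e^{-t}\sum_{j\ge0}t^j\nu^{*j}/j!$ be the law at time $t$ of the continuous-time random walk. It is symmetric and $\int\rho\dd\mu_t=e^{-t\Delta}$. Hence, when $V_\rho\neq0$,
\[
\gap_{\mu_t}(\rho)=1-\exp\big(-t\gap_\mu(\rho)\big).
\]
Since $1-e^{-1}>1/2$ and $1-e^{-x}\le x$, we obtain the following.

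\begin{lemma}\label{lem:speed}
Let $m>0$ and $t=1/m$. If $\gap_\mu(\rho)\ge m$, then $\gap_{\mu_t}(\rho)\ge1/2$. If $\gap_{\mu_t}(\rho)\ge c$, then $\gap_\mu(\rho)\ge cm$.
\end{lemma}

So, to show for all $\mu$ that one gap is at least $c$ times the minimum of some others, we may assume that the others are at least $1/2$ and prove that the first is at least $c$.

\subsection{Systems and group extensions}

A \textbf{$\Gamma$ system} is a standard probability space $X$ with a measure preserving Borel action of $\Gamma$. We write $\gap(X)$ for the gap of $L^2_0(X)$, and say that $X$ has a spectral gap if it is positive. A continuous homomorphism from $\Gamma$ to a compact group $G$ makes $G$ a system, and makes each representation of $G$ a representation of $\Gamma$. For irreducible $\pi$ put
\[
g_X(\pi)=\gap\big(\pi\otimes L^2(X)\big)=\gap\big(\bar\pi\otimes L^2(X)\big).
\]
The Peter--Weyl theorem gives
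\begin{equation}\label{eq:PW}
\gap(G\times X)=\min\Big\{\gap(X),\ \inf_{\pi\ne1}g_X(\pi)\Big\}.
\end{equation}

We call $X$ a \textbf{group extension} of $Y$ if $X=Y\times H$ for a compact group $H$ with Haar measure, and $\gamma(y,h)=(\gamma y,\alpha(\gamma,y)h)$ for a Borel cocycle $\alpha:\Gamma\times Y\to H$. For a finite-dimensional representation $\sigma$ of $H$, the group $\Gamma$ acts on $L^2(Y,V_\sigma)$ by
\[
(\gamma f)(\gamma y)=\sigma(\alpha(\gamma,y))f(y).
\]
Again by Peter--Weyl, $L^2(X)$ is the sum over irreducible $\sigma$ of $\dim\sigma$ copies of this representation.

We identify $\bar\pi\otimes L^2(Y,V_\sigma)$ with $L^2(Y,\Hom(V_\pi,V_\sigma))$. The energy of an element $A$ is then given by
\begin{equation}\label{eq:energy}
\En(A)^2=\iint\big\|\sigma(\alpha(\gamma,y))A(y)-A(\gamma y)\pi(\gamma)\big\|^2\dd y\dd\mu(\gamma),
\end{equation}
and
\begin{equation}\label{eq:gX}
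2g_X(\pi)=\inf\big\{\En(A)^2 : \|A\|=1\big\}.
\end{equation}
The infimum is the same whether $\sigma$ runs over the irreducible representations of $H$ or over all finite-dimensional ones.

A measure on $G\times H$ is the special case in which $\Gamma=G\times H$, the base $Y$ is a point and $X=H$. Then $\gap(G\times Y)=\gap(\mu_G)$, $\gap(X)=\gap(\mu_H)$ and $\gap(G\times X)=\gap(\mu)$.

\subsection{Absolute values}

For a linear map $A$ write $|A|=(A^*A)^{1/2}$. We use the inequality of Araki and Yamagami \cite{AY},
\begin{equation}\label{eq:AY}
\big\||A|-|B|\big\|\le\sqrt2\,\|A-B\|.
\end{equation}
It applies to maps between two different spaces, since these can be viewed as operators on the direct sum.

\section{Finite test sets}\label{sec:test}

We identify $\pi\otimes\bar\pi$ with the action of $G$ on $\End(V_\pi)$ by conjugation. If $\pi$ is irreducible, Schur's lemma says that the invariant vectors are the scalars. So any invariant subspace containing a non-scalar operator has a non-trivial irreducible constituent.

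\begin{proposition}\label{prop:test}
Every group $G$ as in Theorem~\ref{thm:main} has a finite test set. If its Lie factors are connected and semisimple, the test set can be chosen so that each image $\tau(G)$ is either finite or connected with simple Lie algebra.
\end{proposition}

\begin{proof}
There are finitely many one-dimensional representations, and they have finite image. It remains to handle an irreducible $\pi$ of dimension greater than one.

First let $G$ be a Lie group, with complexified Lie algebra $\mathfrak g_\C$ and identity component $G^\circ$. The subspace $\mathrm d\pi(\mathfrak g_\C)$ of $\End(V_\pi)$ is a quotient of the adjoint representation. If it contains a non-scalar operator, then $\pi\otimes\bar\pi$ contains one of the finitely many non-trivial constituents of $\mathfrak g_\C$. Otherwise $\pi(G^\circ)$ consists of scalars, and $\pi\otimes\bar\pi$ contains a non-trivial irreducible representation of the finite group $G/G^\circ$.

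When $G$ is connected and semisimple, only the first case occurs. The representations on the complexified simple ideals then form a test set, and their images are connected with simple Lie algebra.

Next let $G$ be finitely generated, with an open normal pro-$p$ subgroup $N$. Then $N$ is finitely generated, so its Frattini subgroup $M$ is open, and $M$ is normal in $G$. We claim that $\pi|_M$ is reducible. This is clear if $\pi|_N$ is reducible. Otherwise $\pi|_N$ is an irreducible representation of a finite $p$-group, of dimension greater than one. It is therefore induced from a proper open subgroup, and hence from a maximal one. That subgroup is normal of index $p$ and contains $M$. The restriction of $\pi$ to it is a sum of $p$ representations, which proves the claim.

It follows that the commutant of $\pi(M)$ contains a non-scalar operator. This commutant is invariant under $G$, so $\pi\otimes\bar\pi$ contains a non-trivial irreducible representation of the finite group $G/M$.

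Finally, an irreducible representation of a finite product is a tensor product $\pi=\bigotimes\pi_i$. If $\dim\pi>1$ then $\dim\pi_i>1$ for some $i$, and $\pi\otimes\bar\pi$ contains $\pi_i\otimes\bar\pi_i$.
\end{proof}

\section{Spectral gap for towers of group extensions}\label{sec:lift}

Fix a group extension $X=Y\times H$ and a continuous homomorphism $\Gamma\to G$. By an \textbf{isometric field} from $\pi$ to $\sigma$ we mean a measurable map $W:Y\to\Hom(V_\pi,V_\sigma)$ whose values are isometries. The \textbf{defect} of an irreducible representation $\pi$ of $G$ is
\[
d(\pi)=\inf\frac{\En(W)}{\sqrt{\dim\pi}},
\]
where $W$ runs over the isometric fields from $\pi$ to all finite-dimensional representations of $H$. Clearly $d(\bar\pi)=d(\pi)$. Since $\|W\|^2=\dim\pi$, formula \eqref{eq:gX} gives
\begin{equation}\label{eq:lower}
2g_X(\pi)\le d(\pi)^2.
\end{equation}
We first prove a converse to \eqref{eq:lower}, and then show that the defect is subadditive under tensor products. Together these two facts give Theorem~\ref{thm:lift}.

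\subsection{Almost intertwiners are almost isometric}

The next lemma uses the polar decomposition in a way that is familiar from operator algebras and quantum expanders; compare \cite{Connes,Pisier}.

\begin{lemma}\label{lem:flat}
Suppose that $\gap(G\times Y)\ge1/2$. Let $\pi$ be irreducible of dimension $n$, and let $A$ be a unit vector in $L^2(Y,\Hom(V_\pi,V_\sigma))$.
\begin{enumerate}
\item[(i)] The number $a=n^{-1/2}\int\Tr|A(y)|\dd y$ satisfies $1-2\En(A)^2\le a^2\le1$.
\item[(ii)] If $\dim\sigma\ge n$, there is an isometric field $W$ from $\pi$ to $\sigma$ with $\En(W)\le5\sqrt n\,\En(A)$.
\end{enumerate}
Consequently
\begin{equation}\label{eq:upper}
d(\pi)^2\le50\,g_X(\pi).
\end{equation}
\end{lemma}

\begin{proof}
View $|A|$ as a unit vector in $L^2(Y,\End(V_\pi))=\pi\otimes\bar\pi\otimes L^2(Y)$. The map $A\mapsto|A|$ commutes with the action of $\Gamma$, so \eqref{eq:AY} gives $\En(|A|)^2\le2\En(A)^2$.

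Write $|A|=aI/\sqrt n+R$, with $R$ orthogonal to the constant field $I$. Then $a\ge0$ and $a^2+\|R\|^2=1$. The trivial representation occurs exactly once in $\pi\otimes\bar\pi$. Hence the orthogonal complement of $I$ is a sum of $L^2_0(Y)$ and of representations $\tau\otimes L^2(Y)$ with $\tau$ irreducible and non-trivial. By \eqref{eq:PW} its gap is at least $1/2$. Thus
\[
\|R\|^2\le\En(R)^2=\En(|A|)^2\le2\En(A)^2,
\]
which proves (i).

If $\dim\sigma\ge n$, we can extend the partial isometry in the polar decomposition of $A(y)$ to an isometry $W(y)$, measurably in $y$. Then $A=W|A|$, and
\[
\|A-W/\sqrt n\|^2=\big\||A|-I/\sqrt n\big\|^2=2-2a\le2(1-a^2)\le4\En(A)^2.
\]
Therefore $\En(W/\sqrt n)\le\En(A)+2\|A-W/\sqrt n\|\le5\En(A)$, which proves (ii).

Adding trivial summands to $\sigma$ does not change $\En(A)$. So the condition $\dim\sigma\geq n$ can always be arranged, and \eqref{eq:upper} follows from \eqref{eq:gX}.
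\end{proof}

\subsection{The defect is subadditive}

A subrepresentation may occupy a tiny proportion of a tensor product, so an error that is small on average might be expected to concentrate on it. Schur's lemma prevents this.

\begin{lemma}\label{lem:tensor}
Let $\pi_1,\dots,\pi_l$ be irreducible representations of $G$, and let $W_i$ be an isometric field from $\pi_i$ to $\sigma_i$. Let $\iota$ be an isometric intertwiner from a representation $\tau$ of $G$ into $\pi_1\otimes\dots\otimes\pi_l$. Then $W=(W_1\otimes\dots\otimes W_l)\iota$ is an isometric field from $\tau$ to $\sigma_1\otimes\dots\otimes\sigma_l$, and
\[
\frac{\En(W)}{\sqrt{\dim\tau}}\le\sum_{i=1}^l\frac{\En(W_i)}{\sqrt{\dim\pi_i}}.
\]
In particular, $d(\tau)\le2d(\pi)$ whenever $\pi$ is irreducible and $\tau$ is an irreducible constituent of $\pi\otimes\bar\pi$.
\end{lemma}

\begin{proof}
For $B\in\End(V_{\pi_i})$, let $B^{(i)}$ act as $B$ on the $i$th factor and as the identity on the others. The projection $\iota\iota^*$ commutes with $G$, so the functional $B\mapsto\Tr(\iota^*B^{(i)}\iota)$ is invariant under conjugation by $\pi_i(G)$. By Schur's lemma it is a multiple of the trace. Evaluating at $B=I$ gives
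\begin{equation}\label{eq:marginal}
\frac{\Tr(\iota^*B^{(i)}\iota)}{\dim\tau}=\frac{\Tr B}{\dim\pi_i}.
\end{equation}

Fix $(\gamma,y)$ and consider the isometries $S_i=\sigma_i(\alpha(\gamma,y))W_i(y)$ and $T_i=W_i(\gamma y)\pi_i(\gamma)$. Since $\iota$ intertwines, the map whose norm appears in \eqref{eq:energy} for $W$ is
\[
\Big(\bigotimes_iS_i-\bigotimes_iT_i\Big)\iota
=\sum_{i=1}^l\big(T_1\otimes\dots\otimes T_{i-1}\otimes(S_i-T_i)\otimes S_{i+1}\otimes\dots\otimes S_l\big)\iota.
\]
The squared norm of the $i$th term is $\Tr(\iota^*B^{(i)}\iota)$, where $B=(S_i-T_i)^*(S_i-T_i)$. By \eqref{eq:marginal} this equals $\|S_i-T_i\|^2\dim\tau/\dim\pi_i$. The triangle inequality in $L^2(\Gamma\times Y)$ finishes the proof.
\end{proof}

\subsection{Spectral gap lifts through group extensions}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
By Lemma~\ref{lem:speed} we may assume that $\gap(G\times Y)$, $\gap(X)$ and all $g_X(\tau)$ with $\tau\in\mathcal T$ are at least $1/2$. By \eqref{eq:PW} it is enough to show that $g_X(\pi)\ge1/200$ for every non-trivial irreducible $\pi$.

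If $\dim\pi=1$, then $\pi\in\mathcal T$ and there is nothing to prove. Otherwise some $\tau\in\mathcal T$ occurs in $\pi\otimes\bar\pi$. Then \eqref{eq:lower}, Lemma~\ref{lem:tensor} and \eqref{eq:upper} give
\[
1\le2g_X(\tau)\le d(\tau)^2\le4d(\pi)^2\le200\,g_X(\pi).\qedhere
\]
\end{proof}

\subsection{Spectral gap survives a finite-dimensional twist}

It remains to deal with each member of a finite test set. Statements of the following kind are standard for strongly ergodic actions, and we include a proof.

\begin{lemma}\label{lem:twist}
Suppose that $\mu$ is adapted and that the system $X$ has a spectral gap. Let $\tau$ be a finite-dimensional representation of $\Gamma$. If $\tau\otimes L^2(X)$ has no non-zero invariant vector, then its gap is positive.
\end{lemma}

\begin{proof}
Suppose not, and put $n=\dim\tau$. Then $0$ lies in the spectrum of $\Delta$ on $L^2(X,V_\tau)$ without being an eigenvalue. So the spectral subspace of every neighbourhood of $0$ is infinite-dimensional. Given $\epsilon>0$, we can therefore find orthonormal $f_1,\dots,f_{n+1}$ with $\En(f_i)\le\epsilon$.

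Let $A(x):\C^{n+1}\to V_\tau$ have columns $f_i(x)$. View $|A|$ as a matrix of functions on $X$, and let $M=\int|A|$. By \eqref{eq:AY} and the spectral gap of $X$,
\[
\delta^2:=\int\big\||A(x)|-M\big\|^2\dd x\le\frac{(n+1)\epsilon^2}{\gap(X)}.
\]
Orthonormality gives
\[
I=\int|A|^2=M^2+\int(|A|-M)^2,
\]
so $M^2\ge(1-\delta^2)I$. On the other hand $|A(x)|$ has a kernel for every $x$, whence $\||A(x)|-M\|^2\ge1-\delta^2$. Thus $\delta^2\ge1/2$, which is false for small $\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tower}]
Let $X_0,X_1,\dots,X_k=X$ be the tower, with $X_0$ a point. By hypothesis $G\times X_0$ has a spectral gap. Each $X_j$ is a factor of $X$, so $X_j$ has a spectral gap and $G\times X_j$ is ergodic. Lemma~\ref{lem:twist} then gives $g_{X_j}(\tau)>0$ for each of the finitely many $\tau$ in the test set. By Theorem~\ref{thm:lift}, if $G\times X_{j-1}$ has a spectral gap then so does $G\times X_j$.
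\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is clear that (i) implies (ii). For the converse, apply Proposition~\ref{prop:test} and Corollary~\ref{cor:tower} with $\Gamma=G\times H$ and $X=H$.
\end{proof}

\subsection{An example}

\begin{example}\label{ex}
The conclusion of Theorem~\ref{thm:main} fails when $G=H$ is the circle. It also fails when $G=H=S^{\mathbb N}$ for a non-abelian finite simple group $S$, although this group is perfect.
\end{example}

\begin{proof}
Let $\mu$ be the law of $(x,xu)$, where $x$ has Haar distribution and $u$ is independent of $x$ and has full support. Then $\mu$ has full support and both marginals are Haar measure. For a non-trivial irreducible $\pi$, testing $\bar\pi\otimes\pi$ on the identity operator gives
\[
2\gap(\mu)\le\frac{\mathbb E\|\pi(u)-I\|^2}{\dim\pi}.
\]
On the circle, let $u$ be a random root of unity that takes every such value with positive probability, and let $\pi_j(z)=z^{j!}$. On $S^{\mathbb N}$, let the coordinates of $u$ be independent, the $j$th being uniform with probability $1/j$ and the identity otherwise, and let $\pi_j$ factor through the $j$th coordinate. In both cases the right-hand side tends to $0$ along $\pi_j$.
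\end{proof}

\section{Proofs of Theorems~\ref{thm:uniform} and~\ref{thm:finite}}\label{sec:uniform}

In this section $\Gamma=G\times H$, the base $Y$ is a point and $X=H$.

\subsection{Proof of Theorem~\ref{thm:uniform}}

We use two classical results. By a theorem of Montgomery and Zippin \cite{MZ}, every compact subgroup $L$ of a Lie group has a neighbourhood in which every compact subgroup is conjugate to a subgroup of $L$. By Jordan's theorem, every finite subgroup of $\U(n)$ has an abelian subgroup of index at most some $J(n)$. The use of Jordan's theorem to rule out finite approximations goes back to Turing \cite{Turing}.

\begin{lemma}\label{lem:image}
Let $\tau:G\to\U(n)$ be irreducible, and suppose that $L=\tau(G)$ is finite, or connected with simple Lie algebra. There is $\epsilon(\tau)>0$ with the following property. If both marginals of a measure $\mu$ on $G\times H$ have gap at least $1/2$, and $\sigma$ is an irreducible representation of $H$ with $\gap(\bar\tau\otimes\sigma)<\epsilon(\tau)$, then $\sigma$ is equivalent to a representation on $\C^n$ with image $L$.
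\end{lemma}

\begin{proof}
Suppose there are counterexamples $(H_j,\mu_j,\sigma_j)$, with unit vectors $A_j\in\Hom(\C^n,V_{\sigma_j})$ whose energies tend to $0$.

Apply Lemma~\ref{lem:flat}(i) to $A_j$, and also to $A_j^*$ with the roles of the two groups exchanged. Since $\Tr|A_j|=\Tr|A_j^*|$, we get $\dim\sigma_j/n\to1$. So $\dim\sigma_j=n$ for large $j$, and the isometry given by Lemma~\ref{lem:flat}(ii) is unitary. After conjugating $\sigma_j$ by it, we have
\begin{equation}\label{eq:close}
\int\|\sigma_j(h)-\tau(g)\|^2\dd\mu_j(g,h)\to0.
\end{equation}

Put $L_j=\sigma_j(H_j)$, and write $m_K$ for the Haar measure of a compact group $K$. Let $\rho$ be a finite-dimensional representation of $\U(n)$. By \eqref{eq:close}, the operators $\Delta$ formed from $\mu_j$ for $\rho\circ\tau$ and for $\rho\circ\sigma_j$ differ by $o(1)$. Both have spectrum in $\{0\}\cup[1/2,2]$, so the projections onto their kernels also differ by $o(1)$. These projections are $\int\rho\dd m_L$ and $\int\rho\dd m_{L_j}$. Hence $m_{L_j}\to m_L$ weakly.

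If $l$ is a limit point of elements $l_j\in L_j$, then translation by $l$ preserves $m_L$, so $l\in L$. Thus $L_j$ eventually lies in any given neighbourhood of $L$. The theorem of Montgomery and Zippin gives $u_j\in\U(n)$ with
\[
L_j':=u_jL_ju_j^{-1}\le L.
\]
Pass to a subsequence along which $u_j\to u$. Then $m_{L_j'}\to m_{uLu^{-1}}$, so $uLu^{-1}\le L$. These two groups have the same dimension and the same number of components, so they are equal. Therefore $m_{L_j'}\to m_L$. We show that $L_j'=L$ for large $j$, which contradicts the choice of $\sigma_j$.

This is immediate when $L$ is finite. Suppose that $L$ is connected, with simple Lie algebra $\mathfrak l$. The projections of $\End(\mathfrak l_\C)$ onto the commutants of $\Ad(L_j')$ converge to the corresponding projection for $L$, which has rank one. So for large $j$ the group $L_j'$ acts irreducibly on $\mathfrak l$, and its Lie algebra is $\mathfrak l$ or $0$. In the first case $L_j'=L$.

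If the second case occurred infinitely often, Jordan's theorem would give the set of commuting pairs measure at least $J(n)^{-2}$ under $m_{L_j'}\otimes m_{L_j'}$ for those $j$. This set is closed, so the same bound would hold under $m_L\otimes m_L$. But the commuting pairs form a null set in a connected non-abelian Lie group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Take $\mathcal T$ from Proposition~\ref{prop:test}. By Lemma~\ref{lem:speed} we may assume that the three terms in the minimum are at least $1/2$. Lemma~\ref{lem:image} then gives $g_H(\tau)\ge\min\{1/2,\epsilon(\tau)\}$ for every $\tau\in\mathcal T$. By Theorem~\ref{thm:lift}, $\gap(\mu)$ is at least a positive constant depending only on $G$.

For the last assertion, note that a group $\sigma(H)=\tau(G)$ would be a non-trivial common quotient.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:finite}}

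Gluck \cite{Gluck} proved that there is an absolute constant $C$ with the following property. If $G$ is a finite simple group of Lie type over $\F_q$, then $|\chi(g)|\le Cq^{-1/2}\chi(1)$ for every non-trivial irreducible character $\chi$ and every $g\ne1$.

In rank at most $r$, the order $|G|$ is bounded by a fixed power of $q$. Also $|\chi(g)|<\chi(1)$ in each of the finitely many groups with $q$ small. So there is $b=b(r)>0$ with
\begin{equation}\label{eq:Gluck}
|\chi(g)|\le|G|^{-b}\chi(1)\qquad(\chi\ne1,\ g\ne1).
\end{equation}

\begin{lemma}\label{lem:hom}
There is $\eta=\eta(r)>0$ with the following property. Let $G$ be as in Theorem~\ref{thm:finite}, and suppose that both marginals of $\mu$ have gap at least $1/2$. If $d(\pi)<\eta$ for some non-trivial irreducible $\pi$, then there is a continuous surjective homomorphism $\phi:H\to G$ with $\mu\{g\ne\phi(h)\}\le1/100$.
\end{lemma}

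\begin{proof}
Put $n=\dim\pi$ and $\tr=\Tr/n$, and define $\beta>0$ by $\beta^2=2(1-60^{-b})$. Since $|G|\ge60$, the bound \eqref{eq:Gluck} gives
\begin{equation}\label{eq:sep}
\|\pi(g)-z\pi(g')\|\ge\beta\sqrt n\qquad(g\ne g',\ |z|=1).
\end{equation}
Choose in turn $\epsilon>0$, an integer $k\ge2$ and $\eta>0$, depending only on $r$, such that
\[
6\sqrt\epsilon<\beta,\qquad60^{1-2b(k-1)}\le\epsilon,\qquad8k^2\eta^2\le\epsilon.
\]
Let $W:V_\pi\to V_\sigma$ be an isometry with $\En(W)\le\eta\sqrt n$.

For a linear map $B$ write $B_j=(B\otimes\bar B)^{\otimes j}$. Let $P_j$ be the projection onto the $G$-invariant vectors of $(\pi\otimes\bar\pi)^{\otimes j}$. For $B\in\End(V_\pi)$ put
\[
M_j(B)=\frac1{|G|}\sum_{g\in G}|\tr(B\pi(g))|^{2j}=n^{-2j}\Tr(B_jP_j).
\]
If $B$ has operator norm at most $1$, the second expression shows that $M_j(B)\le M_j(I)$. The first expression and \eqref{eq:Gluck} give
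\[
M_k(I)\ge\frac1{|G|},\qquad M_{k-1}(I)\le\frac{1+\epsilon}{|G|}.
\]

Let $v$ be a unit vector in the range of $P_k$. Lemma~\ref{lem:tensor}, with $\tau$ trivial, shows that $W_kv$ has energy at most $2k\eta$ in the representation $(\sigma\otimes\bar\sigma)^{\otimes k}$ of $H$. As $\gap(\mu_H)\ge1/2$, this vector is within $2k\eta$ of an $H$-invariant vector. So every $h\in H$ moves it by at most $4k\eta$.

Fix $h$ and put $B=W^*\sigma(h)W$. We have just shown that
\[
\operatorname{Re}\langle B_kv,v\rangle\ge1-8k^2\eta^2\ge1-\epsilon.
\]
Summing over an orthonormal basis of the range of $P_k$ gives $M_k(B)\ge(1-\epsilon)M_k(I)$. Therefore
\[
\max_g|\tr(B\pi(g))|^2\ge\frac{M_k(B)}{M_{k-1}(B)}\ge\frac{1-\epsilon}{1+\epsilon}\ge1-2\epsilon.
\]
It follows that there are $\phi(h)\in G$ and a scalar $z(h)$ of modulus one with
\begin{equation}\label{eq:phi}
\|\sigma(h)W-z(h)W\pi(\phi(h))\|\le2\sqrt{\epsilon n}.
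\end{equation}

Applying \eqref{eq:phi} to $h$, $h'$ and $hh'$ shows that $\pi(\phi(hh'))$ is within $6\sqrt{\epsilon n}$ of a unimodular multiple of $\pi(\phi(h)\phi(h'))$. By \eqref{eq:sep}, the map $\phi$ is a homomorphism. The same two inequalities give
\[
\|\sigma(h)W-W\pi(g)\|\ge4\sqrt{\epsilon n}\qquad\text{whenever }g\ne\phi(h).
\]
Taking $g=1$ shows that $\phi$ is trivial near the identity, hence continuous. Integrating against $\mu$ shows that
\[
\mu\{g\ne\phi(h)\}\le\frac{\eta^2}{16\epsilon}\le\frac1{100}.
\]
Finally, if $\phi(H)\ne G$, then $L^2_0(G)$ has a unit vector fixed by $\phi(H)$. That vector gives $\gap(\mu_G)\le2/100$, contrary to hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Let $m$ be the minimum in the statement, which we may assume is positive, and put $t=1/m$. By Lemma~\ref{lem:speed} both marginals of $\mu_t$ have gap at least $1/2$.

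Let $\phi:H\to G$ be a continuous surjective homomorphism. Its graph $K$ is a subgroup of finite index in $G\times H$, and $\delta:=1-\nu(K)\ge m$. By time $1/\delta$, the number of steps of the continuous-time walk that lie outside $K$ has the Poisson distribution with mean one. If there is exactly one such step, the walk is outside $K$. Hence $\mu_{1/\delta}(K)\le1-1/e$.

Let $\xi$ be the point mass at the coset $K$ in $\ell^2((G\times H)/K)$. Then $\mu_s(K)=\langle e^{-s\Delta}\xi,\xi\rangle$, which is non-increasing in $s$. Since $t\ge1/\delta$, we get $\mu_t\{g\ne\phi(h)\}\ge1/e$.

This holds for every $\phi$. So Lemma~\ref{lem:hom}, applied to $\mu_t$, gives $d(\pi)\ge\eta$ for all non-trivial irreducible $\pi$. By \eqref{eq:upper} and \eqref{eq:PW} we have $\gap(\mu_t)\ge\min\{1/2,\eta^2/50\}$, and Lemma~\ref{lem:speed} completes the proof.
\end{proof}

\section{Applications to Lie groups and congruence quotients}\label{sec:app}

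\begin{proof}[Proof of Corollary~\ref{cor:semisimple}]
A spectral gap passes to quotients. Conversely, let $Z$ be the centre of the group $G$, and let $\mu'$ be the image of $\mu$ in $G/Z$. This quotient is a product of simple groups with trivial centre. Theorem~\ref{thm:main} and induction on the number of factors show that $\gap(\mu')>0$.

Let $\pi$ be a non-trivial irreducible representation of $G$. Its dimension $n$ is at least $2$. For a unit vector $v\in V_\pi$, the operator $R=vv^*-I/n$ satisfies $\|R\|^2\ge1/2$ and $\En(R)^2\le2\En(v)^2$. The traceless operators form a representation of $G/Z$ without invariant vectors, so
\[
\gap(\mu')\le\En(R)^2\le2\En(v)^2.
\]
Thus $\gap(\mu)\ge\gap(\mu')/4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:many}]
Let $\lambda(l)$ be the least gap of a marginal of $\mu$ on at most $l$ coordinates. Fix $l\ge2$. Let $G$ and $H$ be the products over two disjoint non-empty sets of at most $l$ coordinates each, and let $S_i$ be one of the factors of $G$.

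A homomorphism from $H$ onto $S$ factors through a single coordinate, because the images of the factors are commuting normal subgroups of $S$. Apply Theorem~\ref{thm:uniform} to $S_i\times H$, with the adjoint representation as test set. The third term of the minimum is then at least $\lambda(2)\ge\lambda(l)$. So the marginal on $S_i\times H$ has gap at least $c\lambda(l)$, where $0<c\le1$ depends only on $S$.

The adjoint representations of the factors $S_i$ form a test set for $G$. Theorem~\ref{thm:lift} therefore gives $\lambda(2l)\ge(c/200)\lambda(l)$. Iterating from $l=2$ proves the corollary with $C=\log_2(200/c)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:congruence}]
A finitely supported, symmetric, adapted measure on $\SU(2)$ whose support has algebraic entries has a spectral gap \cite{BG,BdS}. The Cayley graphs of the groups $\Gamma_q$ with respect to $F$ form a family of expanders, as $q$ runs over all integers \cite{BV}. So both marginal gaps are bounded below independently of $q$. A connected group and a finite group have no non-trivial common quotient, and Theorem~\ref{thm:uniform} applies.
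\end{proof}

The same proof works with any family of Cayley expanders of $\Gamma$ in place of the groups $\Gamma_q$.

\section{Some open questions}\label{sec:questions}

Our proof of Corollary~\ref{cor:many} loses a constant each time the number of factors doubles.

\begin{question}
Does Corollary~\ref{cor:many} hold with a positive constant independent of $m$ in place of $m^{-C}$?
\end{question}

A similar loss occurs at each level of the tower in Corollary~\ref{cor:tower}, so the argument does not pass to inverse limits.

\begin{question}
Does Corollary~\ref{cor:tower} hold for every measurably distal system $X$?
\end{question}

Finally, our arguments use the gap on all of $L^2_0(G)$, since they pass through $\pi\otimes\bar\pi$.

\begin{question}
Suppose that a finitely generated group has two actions by rotations on spheres of arbitrary dimensions, each with a spectral gap. If the product action is ergodic, must it have a spectral gap?
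\end{question}

\end{document}
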